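# The real Gopakumar–Vafa conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a closed symplectic 6-manifold with an anti-symplectic involution and a real orientation. We prove the real Gopakumar–Vafa conjecture for $X$ in all genera and all Calabi–Yau classes. The real BPS numbers are integers, they vanish in large genus, and they agree modulo 2 with the complex BPS numbers. As an application, the ordinary Gopakumar–Vafa invariant $n_{h,d}$ of the quintic threefold is even whenever $h\equiv d \pmod 2$.

## 1. Introduction

### 1.1 Results

Georgieva [Ge] defined integer counts of real rational curves in strongly semi-positive symplectic manifolds. That hypothesis excludes Calabi–Yau threefolds, where multiple covers contribute and the invariants are only rational. Georgieva and Zinger [GZ1] later constructed real Gromov–Witten invariants in all genera. We show that in the Calabi–Yau case these rational numbers are determined by finitely many integers in each homology class.

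Throughout, $(X,\omega)$ is a closed symplectic 6-manifold and $\phi$ is an involution with $\phi^*\omega=-\omega$. Put
$$\Gamma=\{A\in H_2(X;\mathbb Z): c_1(A)=0,\ \omega(A)>0\},\qquad \bar A=-\phi_*A .$$
A *Real* bundle is a complex bundle with an antilinear involution covering the involution of the base.

A *real orientation* [GZ3, Definition 1.1] consists of a complex line bundle $L$, a homotopy class of Real isomorphisms $\Lambda^3_{\mathbb C}TX\cong L\otimes\phi^*\bar L$, and a compatible spin structure on $TX^\phi\oplus L^*|_{X^\phi}$. It orients $X^\phi$. Every real compact Kähler threefold with trivial canonical bundle has one [GZ2, §1.1].

For $A\in\Gamma$, let $GW_{g,A}$ be the Gromov–Witten invariant. Let $RGW_{g,A}$ be the virtual count of real stable maps of class $A$ from connected genus $g$ curves, with all types of involution on the domain. We use the orientation of [GZ3] multiplied by $(-1)^{g(g-1)/2}$. By [GZ3, Lemma 3.1], this gives the original invariant of [GZ1] whenever the latter is defined.

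Define rational numbers $n_{h,A}$ and $n^{\mathbb R}_{h,A}$, for $h\ge0$, by the triangular systems
$$\sum_{g,A}GW_{g,A}\,t^{2g-2}q^A=\sum_{h,A}n_{h,A}\sum_{k\ge1}\frac1k\Big(2\sin\frac{kt}2\Big)^{2h-2}q^{kA},\tag{1.1}$$
$$\sum_{g,A}RGW_{g,A}\,u^{g-1}q^A=\sum_{h,A}n^{\mathbb R}_{h,A}\sum_{k\ge 1\text{ odd}}\frac1k\Big(2\sinh\frac{ku}2\Big)^{h-1}q^{kA}.\tag{1.2}$$

The following is the real Gopakumar–Vafa conjecture. It comes from Bouchard–Florea–Mariño [BFM] and Walcher [Wa], and we state it in the form used by Georgieva–Ionel [GI].

**Theorem A.** *Suppose $(X,\omega,\phi)$ has a real orientation, and let $A\in\Gamma$.*

1. *(Integrality) $n^{\mathbb R}_{h,A}\in\mathbb Z$ for all $h$.*
2. *(Finiteness) $n^{\mathbb R}_{h,A}=0$ for all sufficiently large $h$.*
3. *(Parity) If $A=\bar A$, then $n^{\mathbb R}_{h,A}\equiv n_{h,A}\pmod 2$ for all $h$.*

If $A\ne\bar A$, the real invariants vanish. The first consequence concerns the ordinary invariants only.

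**Corollary B.** *For a smooth quintic threefold, $n_{h,d}$ is even whenever $h\equiv d\pmod2$.*

This agrees with the tables of [HKQ]. There $n_{1,3}=609250$, $n_{2,4}=534750$ and $n_{3,5}=-15663750$, whereas $n_{0,1}=2875$ and $n_{3,4}=8625$.

**Corollary C.** *In the setting of Theorem A, every coefficient in $q$ of the real partition function*
$$Z=\exp\Big(\sum RGW_{g,A}\,u^{g-1}q^A+\frac12\sum GW_{g,A}\,(iu)^{2g-2}q^{A+\bar A}\Big)$$
*is a rational function of $y=e^{-u/2}$ whose Laurent expansion at $y=0$ has integer coefficients.*

**Corollary D.** *In the setting of Theorem A, let $A\in\Gamma$ be primitive modulo torsion. For a generic real almost complex structure, $n^{\mathbb R}_{h,A}$ is a signed count of the embedded real curves of genus $h$ and class $A$. In particular, there are at least $|n^{\mathbb R}_{h,A}|$ such curves.*

### 1.2 Previous results

For the complex numbers $n_{h,A}$, integrality is due to Ionel–Parker [IP] and finiteness to Doan–Ionel–Walpuski [DIW]. In the real case the following was known.

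* Pandharipande–Solomon–Walcher [PSW] computed the disk invariants of the real quintic.
* Niu–Zinger [NZ] proved the analogous integrality for classes with $c_1(A)>0$, where multiple covers can be avoided.
* Zamorzaev-Orleanschii [ZO] proved integrality for Calabi–Yau threefolds in genus zero.
* Georgieva–Ionel [GI] proved all three statements for the equivariant theory of local curves. They announced a sequel on compact threefolds, also mentioned in [GZ3]. To my knowledge it has not appeared.

Espreafico [Es] recently observed integrality and parity in B-model predictions for the quintic and the bicubic.

What is new in Theorem A is integrality in all genera, finiteness and parity for compact targets, in classes of arbitrary divisibility.

### 1.3 Method

The main step is Theorem 2.1: any additive, deformation invariant count of curves in $(X,\phi)$ is determined by its values on certain elementary curves. Its proof uses no virtual class. The induction over clusters comes from [IP], the use of cycles and their supports from [DIW], and the universal formulation is in the spirit of Pardon [Pa].

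The real setting raises three further problems.

* Real curves acquire nodes in generic one-parameter families. Our argument uses only that the curves are countable along a path.
* The normal operator of a real curve can degenerate on invariant or on anti-invariant sections. In the second case a conjugate pair of curves is born. We treat both cases with one exactly solvable model.
* The Euler class of the obstruction bundle is not a stable class, so the index bundle does not determine it. We choose elementary models whose obstruction bundles are complex, and then [GI] applies.

As in [IP] and [DIW], the virtual class enters only through standard properties, which are listed in §6.1.

## 2. The reduction theorem

In §§2–5 we assume only that $X^\phi$ is orientable.

Let $\mathcal J$ be the space of smooth $\omega$-tame almost complex structures with $\phi^*J=-J$, with the $C^\infty$ topology. Fix a compatible $J_*\in\mathcal J$. The Cayley transform $J\mapsto(J+J_*)^{-1}(J-J_*)$ identifies $\mathcal J$ with the convex set of $\phi$-invariant $J_*$-antilinear endomorphisms of $TX$ of pointwise norm less than 1. Segments, convex sets and cut-off interpolation in $\mathcal J$ refer to this identification.

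A *curve* is the image $C$ of a simple $J$-holomorphic map from a closed connected Riemann surface. Its conjugate $\bar C=\phi(C)$ is a curve of class $\overline{[C]}$, and $C$ is *real* if $\bar C=C$. A *cycle* is a nonempty finite sum of curves with positive integer multiplicities.

We use two facts from [DIW, §2.1]. Let $J_n\to J$, and let $Z_n$ be $J_n$-cycles of bounded area.

* **(C1)** A subsequence converges to a $J$-cycle $Z$ as currents, and the supports converge in the Hausdorff metric.
* **(C2)** If the limit $Z$ is an embedded curve with multiplicity one, then so is $Z_n$ for large $n$ in the subsequence. The convergence is then $C^1$, hence smooth by elliptic regularity.

Neither statement requires a genus bound.

Let $\mathcal K$ be the space of nonempty compact subsets of $X$, with the Hausdorff distance $d_H$ of a fixed $\phi$-invariant metric. Define
$$\mathcal S_a(J)=\{\operatorname{supp}Z:\ Z\text{ a }J\text{-cycle with connected support},\ c_1(Z)=0,\ \omega(Z)\le a\}\subset\mathcal K .$$
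By (C1), this set is compact and is empty for small $a$. Also by (C1):

**(2.1)** *For closed $\mathcal F\subset\mathcal K$, the condition $\mathcal F\cap\mathcal S_a(J)=\emptyset$ is open in $J$.*

Fix $E>0$. A *cluster* for $J$ is a $\phi$-invariant open and closed subset $\mathcal O\subset\mathcal S_E(J)$. A *count* with values in an abelian group $M$ assigns an element $\nu(J,\mathcal O)\in M$ to each $J\in\mathcal J$ and each cluster, subject to two rules.

* **(Additivity)** $\nu(J,\mathcal O\sqcup\mathcal O')=\nu(J,\mathcal O)+\nu(J,\mathcal O')$.
* **(Invariance)** Let $J_\theta$ be a smooth path in $\mathcal J$. Let $\mathcal W\subset\mathcal K$ be an invariant open set whose boundary misses every $\mathcal S_E(J_\theta)$. Then $\nu(J_\theta,\mathcal W\cap\mathcal S_E(J_\theta))$ is constant.

Elementary clusters are defined in §3.2.

**Theorem 2.1.** *A count that vanishes on all elementary clusters vanishes identically.*

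## 3. Almost complex structures near a curve

Let $C$ be an embedded $J$-curve of genus $h$ with $c_1(C)=0$. Its *normal operator* is the linearized Cauchy–Riemann operator on its normal bundle. It is real-linear and has index zero. We call $C$ *nondegenerate* if this operator is invertible on the space of all sections over $C$.

In this section assume that $\bar C=C$ or $\bar C\cap C=\emptyset$, and put $\Sigma=C\cup\bar C$. Use an invariant $J$-Hermitian metric to split $TX|_\Sigma=T\Sigma\oplus N$. Its exponential map identifies a neighbourhood of $\Sigma$ equivariantly with a neighbourhood of the zero section of $N$. The Real bundle $N$ has degree $2h-2$ on each component.

Let $\mathcal D$ be the affine space of equivariant real-linear Cauchy–Riemann operators on $N$. Kernels and cokernels are always taken over $C$.

* If $C$ is not real, an element of $\mathcal D$ is the same as an arbitrary operator over $C$.
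* If $C$ is real, $D\in\mathcal D$ splits as $D^+\oplus D^-$ on invariant and anti-invariant sections. Both summands have index zero. Indeed, $D$ deforms to a complex-linear operator, for which multiplication by $i$ exchanges them.

Let $\mathcal J_\Sigma\subset\mathcal J$ be the convex set of structures equal to $J$ on $TX|_\Sigma$. With the 0-jet fixed, the normal operator depends affinely on the 1-jet of the structure along $\Sigma$, and hence on the 1-jet of its Cayley transform. So it defines an affine map $\mathcal J_\Sigma\to\mathcal D$.

### 3.1 Prescribing the equation for nearby curves

Let $D\in\mathcal D$, and let $F:N\to\Lambda^{0,1}T^*\Sigma\otimes N$ be a smooth equivariant fibre-preserving map. Choose a Real holomorphic structure on $N$. In local holomorphic coordinates $(z,v)$, write
$$Ds+F(s)=(\partial_{\bar z}s+\psi(z,s))\,d\bar z .$$
Declare $dz$ and $dv+\psi(z,v)\,d\bar z$ to be forms of type $(1,0)$. This defines an anti-invariant almost complex structure $J_{D,F}$ on $N$, independent of the coordinates.

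The graph of a section $s$ is $J_{D,F}$-holomorphic exactly when
$$Ds+F(s)=0.\tag{3.1}$$
Its normal operator is the linearization of (3.1).

If $F$ is small on the zero section, then $J_{D,F}$ is tame near $\Sigma$. We extend it to an element of $\mathcal J$ by interpolating with $J$ outside a smaller neighbourhood. The same cut-off function works for all nearby $F$. If $F$ vanishes on the zero section, the extension lies in $\mathcal J_\Sigma$. In particular, $\mathcal J_\Sigma\to\mathcal D$ is onto.

### 3.2 Elementary curves

This is an equivariant version of a construction of Lee–Parker [LP] and [IP].

Real bundles over a connected real curve are classified by rank, degree and $w_1$ of the real part [BHH, §4.1]. Let $\Theta\to\Sigma$ be a line bundle of degree $h-1$ on each component, and put $\Theta'=\phi^*\bar\Theta$. Since $X^\phi$ is orientable, there are Real isomorphisms
$$N\cong\Theta\oplus\Theta',\qquad Q:\Theta\otimes\Theta'\to K_\Sigma ,$$
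where the involution exchanges $\Theta$ and $\Theta'$.

We can choose the holomorphic structure on $\Theta$ so that $Q$ is holomorphic. Indeed, for any initial choice the error is a conjugation-invariant $(0,1)$-form, and we subtract half of it from $\bar\partial_\Theta$.

Choose a Hermitian metric on $\Theta$, linear in the first variable, and give $\Theta'$ the conjugate metric. Choose an area form $\mu$ with $\phi^*\mu=-\mu$. Define antilinear bundle maps $\beta:\Theta'\to\Lambda^{0,1}\otimes\Theta$ and $\beta':\Theta\to\Lambda^{0,1}\otimes\Theta'$ by
$$Q(\beta w\otimes w_1)=i\,(w_1,w)\,\mu,\qquad Q(v_1\otimes\beta'v)=i\,(v_1,v)\,\mu .$$
Here $\Lambda^{0,1}\otimes K_\Sigma$ is identified with 2-forms by the wedge product. Since $\overline{\phi^*(i\mu)}=i\mu$, the operator
$$D_{\rm el}(v,w)=(\bar\partial v+\beta w,\ \bar\partial w+\beta'v)\tag{3.2}$$
belongs to $\mathcal D$.

**Lemma 3.1.** *If $f:S\to C$ is a nonconstant holomorphic map from a connected closed nodal curve, then $f^*D_{\rm el}$ is injective.*

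*Proof.* Let $(v,w)$ lie in the kernel. On each component of the normalization of $S$, the $(1,0)$-form $\alpha=Q(v\otimes w)\circ df$ satisfies
$$d\alpha=-i(|v|^2+|w|^2)f^*\mu .$$
By Stokes' theorem, $(v,w)$ vanishes on the components where $f$ is nonconstant. On the other components it is constant. It therefore vanishes everywhere, because $S$ is connected. ∎

In particular, $D_{\rm el}$ is invertible. A holomorphic map to $(N,J_{D_{\rm el},0})$ is a holomorphic map $f$ to $\Sigma$ together with an element of $\ker f^*D_{\rm el}$. So $C$ and $\bar C$ are the only curves in $N$.

Hence, if $J_{\rm el}\in\mathcal J$ equals $J_{D_{\rm el},0}$ near $\Sigma$ and $\omega(C)\le E$, then $\{C,\bar C\}$ is a cluster for $J_{\rm el}$. These are the *elementary clusters*.

### 3.3 Walls in the space of operators

Let $\mathcal D^\times\subset\mathcal D$ be the set of invertible operators. We identify cokernels with kernels of formal adjoints, and write $\langle\,,\rangle$ for invariant pointwise real inner products.

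**Lemma 3.2.** *Let $e:\mathcal D^\times\to M$ be constant on every segment contained in $\mathcal D^\times$. Suppose that for every $D_0\in\mathcal D$ with one-dimensional kernel $\mathbb R\kappa$ and cokernel $\mathbb R\eta$, there is an equivariant zeroth-order term $B$ with*
$$\int_C\langle B\kappa,\eta\rangle\ne0,\qquad e(D_0+\varepsilon B)=\pm e(D_0-\varepsilon B)\quad\text{for small }\varepsilon>0 .$$
*Then $e$ is constant up to sign.*

*Proof.* Complete $\mathcal D$ in the $C^2$ norm of the zeroth-order term. This gives a separable affine Banach space, and $e$ extends to a locally constant function on its invertible elements.

Suppose $\dim\ker D=k\ge2$. Choose linearly independent $\kappa_1,\kappa_2$ in the kernel and nonzero $\eta_1,\eta_2$ in the cokernel. If $C$ is real, choose eigenvectors of the involution, with $\kappa_j$ and $\eta_j$ of the same parity. This is possible because $D^\pm$ have index zero. All four sections have isolated zeros.

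The vectors $\kappa_1(z)$ and $\kappa_2(z)$ are independent over $\mathbb R$ for a dense set of $z$. Otherwise $\kappa_2=c\kappa_1$ on a disc, for a real function $c$. Then $\bar\partial c=0$, so $c$ is constant, and this contradicts unique continuation.

We can therefore prescribe both integrals $\int\langle B\kappa_j,\eta_j\rangle$ with a real-linear term $B$ supported near one non-real point. If $C$ is real, adding the conjugate of $B$ makes it equivariant and doubles both integrals.

These integrals are the derivatives of two entries of the Lyapunov–Schmidt matrix $\ker D\to\operatorname{coker}D$. That matrix vanishes at nearby operators with $k$-dimensional kernel. So the locus $\{\dim\ker\ge2\}$ is covered by countably many submanifolds of codimension two. By general position, its open complement $\mathcal U$ is path connected.

The same argument with $k=1$ shows that the non-invertible operators form a hypersurface in $\mathcal U$. A direction $B$ is transverse to it exactly when $\int\langle B\kappa,\eta\rangle\ne0$. Smooth operators are dense in this hypersurface, since a smooth approximation can be moved onto it along a smooth transverse direction.

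By hypothesis, the values of $e$ on its two local sides agree up to sign. Thus $e$ modulo sign extends to a locally constant function on the connected set $\mathcal U$. ∎

## 4. Generic real almost complex structures

**Lemma 4.1.** *There is a residual subset $\mathcal J^*\subset\mathcal J$ with the following properties.*

*(a) For $J\in\mathcal J^*$, no curve has $c_1<0$. The curves with $c_1=0$ are embedded, pairwise disjoint and nondegenerate.*

*(b) Let $\mathcal N\subset\mathcal J$ be open and convex. Any two points of $\mathcal N\cap\mathcal J^*$ are joined by a smooth path $J_\theta$ in $\mathcal N$ such that every $J_\theta$ has only countably many curves with $c_1=0$.*

*Proof.* A finite invariant collection of curves is the image of a simple equivariant map $f:(S,\sigma)\to(X,\phi)$. Here $S$ may be disconnected and $\sigma$ is an antiholomorphic involution.

Consider the linearized Cauchy–Riemann operator at $f$, with $J$ allowed to vary among all tame structures. It is surjective. On its kernel, the linearized evaluation of holomorphic 1-jets at finitely many distinct points is also surjective. This is the usual transversality theorem for simple maps; see [MS, §§3.2, 3.4] and [OZ].

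For an invariant set of points these linear maps are equivariant. By averaging, they remain surjective on invariant vectors. So the universal moduli spaces of simple equivariant maps over $\mathcal J$ are cut out transversely, and so are the incidence conditions below.

The moduli space for fixed $J$ has real expected dimension $c_1(f_*[S])$. By the Sard–Smale theorem, a generic $J$ has no curves with $c_1<0$, and its curves with $c_1=0$ are regular in the equivariant sense. For collections of curves with $c_1=0$, the possible failures of embeddedness have these expected dimensions:

| Condition | Dimension |
|---|---|
| $df=0$ at a real point | $1-3$ |
| $df=0$ at a non-real point | $2-6$ |
| two distinct real points have the same image | $2-3$ |
| a non-real point maps into $X^\phi$ | $2-3$ |
| two distinct non-real, non-conjugate points have the same image | $4-6$ |

The fourth row includes a non-real point having the same image as its conjugate or as a real point. All dimensions are negative. So, generically, the curves with $c_1=0$ are embedded and pairwise disjoint.

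For a non-real curve, equivariant regularity is nondegeneracy. For a real curve it says only that $D^+$ is invertible. Consider the space of pairs $(J,C)$ with $C$ real and embedded, $c_1(C)=0$, and $D^+$ invertible. It is second countable, and its projection to $\mathcal J$ is a local homeomorphism by the implicit function theorem.

The degenerate pairs form a closed subset of this space, and it is nowhere dense. Indeed, along the segment from $J$ to $J_{\rm el}$ in $\mathcal J_\Sigma$, the normal operator varies affinely and is invertible at one end. By analytic Fredholm theory it is invertible at all but finitely many points of the segment. So the degenerate pairs project to a meagre subset of $\mathcal J$. This proves (a).

For (b), choose a path transverse to the projections from all the universal moduli spaces above. For each $J_\theta$, the invariant linearization at any simple equivariant map then has cokernel of dimension at most one.

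Apply this to the union of two distinct orbits $\{C,\bar C\}$ of curves with $c_1=0$. The cokernel of the union is the direct sum of the two cokernels. So for each $\theta$ at most one orbit fails to be equivariantly regular. Every other orbit is an isolated point in one of countably many second countable moduli spaces. Hence there are only countably many. ∎

## 5. Proof of the reduction theorem

Fix a count $\nu$. For $0<a\le E$, consider the statement

> **H($a$):** $\nu(J,\mathcal O)=0$ for every $J\in\mathcal J$ and every cluster $\mathcal O$ disjoint from $\mathcal S_a(J)$.

H($E$) is trivial. In §§5.1–5.2 we assume H($a$). By additivity this implies:

**(5.1)** *For fixed $J$, the value $\nu(J,\mathcal O)$ depends only on $\mathcal O\cap\mathcal S_a(J)$.*

### 5.1 The multiplicity of an isolated curve

Call $(J,C)$ an *isolated pair* if $C$ is an embedded $J$-curve with $c_1(C)=0$ and $a/2<\omega(C)\le a$, and $C$ is an isolated point of $\mathcal S_a(J)$. Here $C$ is allowed to meet $\bar C$. We define a multiplicity $e(J,C)=e(J,\bar C)\in M$.

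Put
$$\rho(S)=\min\{d_H(S,C),d_H(S,\bar C)\},\qquad \mathcal B_r=\{\rho<r\}.$$
Choose $\delta>0$ so that $\rho>2\delta$ on $\mathcal S_a(J)\setminus\{C,\bar C\}$, and so that the closed $2\delta$-neighbourhood of $C$ lies in a tubular neighbourhood. By (2.1), there is a convex open neighbourhood $\mathcal N$ of $J$ such that
$$\rho(\mathcal S_a(J'))\cap[\delta,2\delta]=\emptyset\qquad\text{for all }J'\in\mathcal N .$$

Suppose $J'\in\mathcal N$ has countably many curves with $c_1=0$. Every curve in the tubular neighbourhood of $C$ or of $\bar C$ has $c_1=0$. So $\mathcal B_{2\delta}\cap\mathcal S_E(J')$ is countable, and some $r\in(\delta,2\delta)$ is not a value of $\rho$ on $\mathcal S_E(J')$. Then $\mathcal B_r\cap\mathcal S_E(J')$ is a cluster. By (5.1), the element
$$\nu\big(J',\mathcal B_r\cap\mathcal S_E(J')\big)\tag{5.2}$$
does not depend on $r$.

Along a path as in Lemma 4.1(b), the element (5.2) is defined everywhere. It is locally constant, by (2.1) and invariance. So it is the same for all $J'\in\mathcal N\cap\mathcal J^*$, and we define $e(J,C)$ to be this common value. It does not depend on $\delta$ or $\mathcal N$: take $J'$ close to $J$ and use (2.1) and (5.1).

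Below, sums over curves have one term for each orbit $\{C,\bar C\}$.

**Lemma 5.1.**

*(a) Let $\mathcal O$ be a cluster for $J$, and suppose every element of $\mathcal O\cap\mathcal S_a(J)$ forms an isolated pair with $J$. Then $\nu(J,\mathcal O)=\sum e(J,C)$, summed over these elements.*

*(b) Let $(J,C)$, $\delta$ and $\mathcal N$ be as above, and let $J_1\in\mathcal N$. Suppose every element of $\mathcal B_\delta\cap\mathcal S_a(J_1)$ forms an isolated pair with $J_1$. Then $e(J,C)=\sum e(J_1,C_1)$, summed over these elements.*

*(c) Let $C$ be an embedded $J$-curve with $c_1(C)=0$ and $a/2<\omega(C)\le a$. If $J_n\to J$, $S_n\in\mathcal S_a(J_n)$ and $S_n\to C$, then for large $n$ the $S_n$ are embedded curves converging smoothly to $C$.*

*(d) If the curve in (c) is nondegenerate, then $(J,C)$ is an isolated pair. The multiplicity $e$ is constant in continuous families of such nondegenerate pairs.*

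*Proof.* (a) The set $\mathcal O\cap\mathcal S_a(J)$ is compact and discrete, hence finite. Choose an invariant open $\mathcal W\supset\mathcal O$ whose closure meets $\mathcal S_E(J)$ only in $\mathcal O$. Inside $\mathcal W$, choose disjoint small neighbourhoods of the form $\mathcal B_{2\delta}$ around the finitely many orbits.

Take $J'\in\mathcal J^*$ close to $J$. By invariance, $\nu(J,\mathcal O)=\nu(J',\mathcal W\cap\mathcal S_E(J'))$. By (2.1), $\mathcal W\cap\mathcal S_a(J')$ lies in the union of the corresponding sets $\mathcal B_\delta$. Now apply (5.1), additivity and the definition (5.2).

(b) The set $\mathcal B_\delta\cap\mathcal S_a(J_1)$ is also compact and discrete. Compute $e(J,C)$ by (5.2), using $J'\in\mathcal J^*$ close to $J_1$. Decompose it as in (a), with small neighbourhoods of the orbits $\{C_1,\bar C_1\}$.

(c) Write $S_n=\operatorname{supp}Z_n$ with $\omega(Z_n)\le a$. Every subsequential limit given by (C1) is $mC$ for some $m$ with $m\,\omega(C)\le a$. So $m=1$, and (C2) applies.

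(d) By (c) and the implicit function theorem, $\mathcal S_a(J_1)$ has exactly one element near $C$ for each $J_1$ near $J$. This element is a nondegenerate curve. The claim follows from (b). ∎

### 5.2 Crossing the walls

**Proposition 5.2.** *Assume H($a$), and assume that $\nu$ vanishes on elementary clusters of non-real curves. Let $C$ be a nondegenerate embedded $J$-curve with $c_1(C)=0$ and $a/2<\omega(C)\le a$.*

*(a) If $C$ is not real, then $e(J,C)=0$.*

*(b) If $C$ is real, then $e(J,C)=\pm\nu(J_{\rm el},\{C\})$.*

*Proof.* We prove (a) first and then (b), by the same construction. In case (a), Lemma 5.1(d) lets us perturb $J$ into $\mathcal J^*$, so we may assume $C\cap\bar C=\emptyset$. Thus §3 applies in both cases.

The map $\mathcal J_\Sigma\to\mathcal D$ is affine and onto. By Lemma 5.1(d), if $J'\in\mathcal J_\Sigma$ has invertible normal operator $D$, then $e(J',C)$ depends only on $D$. We denote it by $e(D)$. For the same reason, $e$ is constant on segments in $\mathcal D^\times$. By Lemma 5.1(a),
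$$e(D_{\rm el})=\nu(J_{\rm el},\{C,\bar C\}).$$
It remains to verify the hypothesis of Lemma 3.2.

**The model.** Let $D_0$ have one-dimensional kernel $\mathbb R\kappa$ and cokernel $\mathbb R\eta$. If $C$ is real, then $\kappa$ and $\eta$ are both invariant or both anti-invariant. Put $p=1$ in the anti-invariant case. Put $p=0$ in the invariant case, and also when $C$ is not real.

For $v\in N_z$, let $\ell(v)=\langle v,\kappa(z)\rangle$. For small $\lambda\in\mathbb R$ define
$$F_\lambda(v)=\ell(v)^p\big(\ell(v)^2-\lambda|\kappa|^4\big)\,\eta,\qquad Bv=|\kappa|^{2p+2}\ell(v)\,\eta .$$
If $C$ is real, both maps are equivariant by the choice of $p$. Otherwise we extend them to $\bar C$ by conjugation. We have
$$\int_C\langle B\kappa,\eta\rangle=\int_C|\kappa|^{2p+4}|\eta|^2>0.\tag{5.3}$$

Let $P_\lambda(x)=x^p(x^2-\lambda)$. For $x\in\mathbb R$, direct substitution gives
$$F_\lambda(x\kappa)=P_\lambda(x)|\kappa|^{2p+4}\eta,\qquad d_{x\kappa}F_\lambda=P_\lambda'(x)B .$$

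*Claim.* For small $\lambda$, the $C^0$-small solutions of $D_0s+F_\lambda(s)=0$ over $C$ are exactly the sections $x\kappa$ with $P_\lambda(x)=0$.

These sections are solutions. Conversely, write a small solution as $s=x\kappa+w$, with $w$ orthogonal to $\kappa$ in $L^2$. Then
$$D_0w+P_\lambda(x)|\kappa|^{2p+4}\eta=F_\lambda(x\kappa)-F_\lambda(x\kappa+w).$$
The right side is pointwise at most $\varepsilon|w|$, where $\varepsilon\to0$ as $\lambda\to 0$ and $\|s\|_{C^0}\to0$. By (5.3), the map
$$(w,c)\mapsto D_0w+c|\kappa|^{2p+4}\eta$$
is an isomorphism from $(W^{1,2}\cap\kappa^\perp)\oplus\mathbb R$ to $L^2$. Therefore
$$\|w\|_{W^{1,2}}+|P_\lambda(x)|\le\text{const}\cdot\varepsilon\|w\|_{L^2}.$$
This forces $w=0$ and $P_\lambda(x)=0$, and proves the claim.

Let $J_\lambda\in\mathcal J$ be the extension of $J_{D_0,F_\lambda}$. By Lemma 5.1(c) and the claim, the elements of $\mathcal S_a(J_\lambda)$ near $C$ are exactly the graphs $C_x$ of the sections $x\kappa$ with $P_\lambda(x)=0$. In particular, $(J_0,C)$ is an isolated pair.

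For small $\lambda\ne0$, the normal operator $D_0+P'_\lambda(x)B$ of $C_x$ is invertible, by (5.3). Lemma 5.1(b) gives
$$e(J_0,C)=\sum e(J_\lambda,C_x),\tag{5.4}$$
with one term for each orbit.

**The case $p=0$.** For $\lambda<0$ there are no roots, so $e(J_0,C)=0$. For $\lambda>0$ the roots $x=\pm\sqrt\lambda$ give two orbits.

For either root, consider the equivariant equations
$$D_0s+F_\lambda(s+\theta x\kappa)=0,\qquad 0\le\theta\le1 .$$
They have the solution $(1-\theta)x\kappa$, with the constant invertible linearization $D_0+2xB$. At $\theta=1$ this solution is the zero section, and the almost complex structure lies in $\mathcal J_\Sigma$. By Lemma 5.1(d), $e(J_\lambda,C_x)=e(D_0+2xB)$. So (5.4) gives
$$e(D_0+2\sqrt\lambda\,B)=-e(D_0-2\sqrt\lambda\,B).$$
Only this case occurs for non-real curves. So Lemma 3.2 proves (a).

**The case $p=1$.** For $\lambda=-\varepsilon<0$ the only root is $0$, so $e(J_0,C)=e(D_0+\varepsilon B)$.

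For $\lambda=\varepsilon>0$ the root $0$ contributes $e(D_0-\varepsilon B)$. The other two graphs $C_{\pm\sqrt\varepsilon}$ are exchanged by $\phi$. They are non-real and nondegenerate, so their orbit contributes zero by (a). Hence
$$e(D_0+\varepsilon B)=e(D_0-\varepsilon B).$$
Together with the case $p=0$ and Lemma 3.2, this proves (b). ∎

### 5.3 Proof of Theorem 2.1

Suppose $\nu$ vanishes on elementary clusters. We show that H($a$) implies H($a/2$).

Let $\mathcal O$ be a cluster for $J$ disjoint from $\mathcal S_{a/2}(J)$. Choose an invariant open $\mathcal W\supset\mathcal O$ whose closure meets $\mathcal S_E(J)$ only in $\mathcal O$. Replace $J$ by a nearby $J'\in\mathcal J^*$, and $\mathcal O$ by $\mathcal W\cap\mathcal S_E(J')$. By (2.1) and invariance, this preserves both the disjointness and the value of $\nu$.

By Lemma 4.1(a), every element of $\mathcal O\cap\mathcal S_a(J)$ is now a single nondegenerate embedded curve with area in $(a/2,a]$. Its multiplicity is zero by Proposition 5.2. So $\nu(J,\mathcal O)=0$ by Lemma 5.1(a).

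Thus H($2^{-k}E$) holds for all $k$. For any given $J$, the set $\mathcal S_{2^{-k}E}(J)$ is empty for large $k$. Hence $\nu=0$. ∎

## 6. Proof of Theorem A

### 6.1 Results used

We use the following standard properties of the virtual classes of the complex and real moduli spaces.

* **(V1)** An open and closed subset of a moduli space of virtual dimension zero has a virtual count, and these counts are additive.
* **(V2)** For an open and closed subset of the moduli space over a smooth path in $\mathcal J$, the counts at the two ends agree.
* **(V3)** Suppose an oriented vector orbibundle is added to the obstruction bundles of a Kuranishi structure, without changing the Kuranishi maps. Then the virtual class is capped with the Euler class of that orbibundle.

We also use the local theory of curves. For a partition $\pi$, let $\pi'$ be its conjugate, $\operatorname{rk}\pi$ the length of its diagonal, and $\operatorname{hk}(\square)$ the hook length of a box. Define
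$$G_h(t,q)=\log\sum_\pi q^{|\pi|}\prod_{\square\in\pi}\Big(2\sin\frac{\operatorname{hk}(\square)t}2\Big)^{2h-2},$$
$$R_h(u,q)=\log\sum_{\pi=\pi'}q^{|\pi|}\Big((-1)^{\frac{|\pi|-\operatorname{rk}\pi}2}\prod_{\square\in\pi}2\sinh\frac{\operatorname{hk}(\square)u}2\Big)^{h-1}-\frac12G_h(iu,q^2).$$

Let $C$ have genus $h$, and let $\Theta,\Theta'$ be holomorphic line bundles of degree $h-1$. On the moduli spaces of connected genus $g$, degree $d$ stable maps to $C$, put
$$V=-\operatorname{Ind}\bar\partial_\Theta,\qquad V'=-\operatorname{Ind}\bar\partial_{\Theta'} .$$
Both have complex rank $b=g-1-d(h-1)$.

**Theorem 6.1** (Bryan–Pandharipande, Ionel–Parker, Georgieva–Ionel).

*(a)* [BP, §7]; *see also* [IP, §3]. *The anti-diagonal local invariants are given by*
$$\sum_{d\ge1,\,g}t^{2g-2}q^d\,(-1)^b\!\int_{[\overline{\mathcal M}_g(C,d)]^{\rm vir}}c_{2b}(V+\overline{V'})=G_h(t,q).$$

*(b)* [GI, Theorem 1.1 and §1]. *Let $C$ carry any real structure and any real orientation (called twisted orientation data in* [GI]*). Then*
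$$\sum_{d\ge1,\,g}u^{g-1}q^d\int_{[\overline{\mathcal M}^{\mathbb R}_g(C,d)]^{\rm vir}}c_b(V)=R_h(u,\pm q),$$
*where the sign depends on the real orientation.*

*(c)* [IP, Proposition 3.4], [GI, Theorem 10.1]. *Expand $G_h$ as in (1.1) and $R_h$ as in (1.2). Both families of coefficients are integers and vanish in large genus for each degree. The two families are congruent modulo 2.*

Only odd $k$ occur in (1.2). So replacing $q$ by $-q$ multiplies the degree $d$ BPS coefficients of $R_h$ by $(-1)^d$, and (c) also holds for $R_h(u,-q)$.

### 6.2 The contribution of an elementary cluster

The image of a stable map depends continuously on the map, as a point of $\mathcal K$. So a cluster $\mathcal O$ defines an open and closed subset of each complex or real moduli space of class $A\in\Gamma$ with $\omega(A)\le E$. By (V1), it contributes a pair of series to the left sides of (1.1) and (1.2), truncated at area $E$.

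**Proposition 6.2.** *The contribution of an elementary cluster $\{C,\bar C\}$ of genus $h$ is the truncation of*
$$\big(G_h(t,q^{[C]}),\ R_h(u,\pm q^{[C]})\big)\qquad\text{if }C=\bar C,$$
$$\big(G_h(t,q^{[C]})+G_h(t,q^{[\bar C]}),\ 0\big)\qquad\text{if }C\ne\bar C .$$

*Proof.* A real map with connected domain has a connected invariant image. This gives the zero in the second line. It remains to compute the contribution of the maps with image $C$.

**Step 1: the obstruction bundle.** A map to $N$ is a pair $(f,\xi)$, where $f$ maps to $C$ and $\xi$ is a section of $f^*N$. Using the Chern connection, the Cauchy–Riemann operator of $J_{D_{\rm el},0}$ has the form
$$(f,\xi)\mapsto(\bar\partial f,\ D_f\xi).$$
Here $D_f$ is linear in $\xi$, and it equals $f^*D_{\rm el}$ when $f$ is holomorphic.

By Lemma 3.1, $D_f$ is injective for $f$ in the moduli space of maps to $C$, and hence for nearby $f$. Its cokernels form an orbibundle $\mathrm{Ob}$.

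Take a Kuranishi chart for maps to $C$, and enlarge its obstruction space by a complement to the image of $D_f$. The thickened equation then forces $\xi=0$. So we obtain a chart for maps to $X$ with the same base and Kuranishi map, and with $\mathrm{Ob}$ added to the obstruction bundle. By (V3), the contribution is the integral of the Euler class of $\mathrm{Ob}$ over the virtual class of maps to $C$. Compare [IP, §3] and [Zi].

For real maps the same argument applies to invariant sections. The bundle is then $\mathrm{Ob}^+=\operatorname{coker}D_f^+$.

**Step 2: a complex structure.** Put $I(v,w)=(iv,-iw)$ on $\Theta\oplus\Theta'$. Since $\beta$ and $\beta'$ are antilinear, $I$ commutes with each operator
$$(v,w)\mapsto(\bar\partial v+\theta\beta w,\ \bar\partial w+\theta\beta'v),\qquad0\le\theta\le1 .$$
It also commutes with the real structure, which is antilinear and exchanges the two summands.

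So $I$ makes $\mathrm{Ob}$ and $\mathrm{Ob}^+$ complex orbibundles, of ranks $2b$ and $b$. Deform to $\theta=0$, and identify invariant sections with their first components. In complex K-theory this gives
$$[\mathrm{Ob}]=V+\overline{V'},\qquad[\mathrm{Ob}^+]=V .$$
For the orientations defined by $I$, the two Euler classes are therefore $c_{2b}(V+\overline{V'})$ and $c_b(V)$.

**Step 3: the complex orientation.** Complex Gromov–Witten theory uses the orientation defined by $i$ at $\theta=0$. It differs from the orientation defined by $I$ by the sign $(-1)^b$. So Theorem 6.1(a) gives the contribution $G_h$.

**Step 4: the real orientation.** We recall the construction of [GZ3, §3] and [GI, Appendix]. For a real map $f$ and a Real bundle $W$ on its target, let $\det(W)$ be the determinant line of a Cauchy–Riemann operator on invariant sections of $f^*W$. Let $\det_0$ be the orientation line of the deformations of the real domain.

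Let $Y$ be a target of odd complex dimension $n$. A real orientation on $Y$ determines a homotopy class of Real trivializations of
$$f^*(TY\oplus L^*\oplus\phi^*\bar L^*).$$
This is the class that induces the given determinant isomorphism and spin structure. Projection to the first summand gives $\det(L^*\oplus\phi^*\bar L^*)$ a complex orientation.

These data identify the orientation line $\det(TY)\otimes\det_0$ of the moduli space with $\det(\mathbb C)^{\otimes(n+2)}\otimes\det_0$. The latter is oriented by a fixed orientation of $\det(\mathbb C)\otimes\det_0$, together with the orientation of $\det(\mathbb C)^{\otimes2}$ as a square.

Now take $Y=X$. Since $c_1(C)=0$, the bundle $L|_C$ has degree zero, and we trivialize it. The real orientation of $X$ then gives a Real trivialization of $TX|_C\oplus\mathbb C^2$. The real and complex Stiefel manifolds of 2-frames in dimension 5 are 2-connected. So this trivialization is homotopic to $\mathfrak t\oplus\mathrm{id}$ for a Real trivialization $\mathfrak t$ of
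$$TX|_C=TC\oplus\Theta\oplus\phi^*\bar\Theta .$$
The trivialization $\mathfrak t$ defines a real orientation on the curve $C$, with $\Theta$ in the role of $L^*$.

For a real map $f$ to $C$, we now have two orientations of
$$\det(TX)\otimes{\det}_0=\det(TC)\otimes\det(\Theta\oplus\phi^*\bar\Theta)\otimes{\det}_0 .$$
The first is the orientation for the target $C$, tensored with the complex orientation of the middle factor. That complex orientation is the one defined by $I$. The second is the orientation for the target $X$.

Both use the trivialization $f^*\mathfrak t$. The second involves one extra factor $\det(\mathbb C^2)$, which has its complex orientation on one side of the identification and its square orientation on the other. These differ by $(-1)^{g(g-1)/2}$ [GZ3, Lemma 3.1], which is exactly the sign in our definition of $RGW$.

So the real contribution in genus $g$ and degree $d$ is $\int c_b(V)$, and Theorem 6.1(b) completes the proof. ∎

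*Remark.* An extra factor $(-1)^b$ or $(-1)^{g-1}$, from another convention for determinant lines, would not affect the statement. The formula for $R_h$ shows that the integrals vanish for odd $b$. For even $b$ we have $(-1)^{g-1}=(-1)^{d(h-1)}$, which is absorbed in the sign $\pm q$.

### 6.3 Conclusion

Fix $E$. Let $\Lambda$ be the group of pairs of series of the form of the left sides of (1.1) and (1.2), with arbitrary rational coefficients, truncated at area $E$. Such a pair has BPS coefficients $n_{h,A}$ and $n^{\mathbb R}_{h,A}$ for all $A\in\Gamma$ with $\omega(A)\le E$.

Let $\mathcal G\subset\Lambda$ be the subgroup of pairs for which:

* all BPS coefficients are integers;
* for each $A$, only finitely many of them are nonzero;
* $n_{h,A}\equiv n^{\mathbb R}_{h,A}\pmod2$ whenever $A=\bar A$.

Let $\nu(J,\mathcal O)\in\Lambda/\mathcal G$ be the class of the contribution of the cluster $\mathcal O$. By (V1) and (V2), $\nu$ is a count.

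By Proposition 6.2 and Theorem 6.1(c), $\nu$ vanishes on elementary clusters of real curves. For a non-real curve, the same results give integrality and finiteness. Parity also holds in that case. Indeed, if $A=\bar A$, then $d[C]=A$ is equivalent to $d[\bar C]=A$, so the complex coefficient of $A$ is even, while the real coefficient is zero.

By Theorem 2.1, $\nu(J,\mathcal S_E(J))=0$. In other words, the truncation of the full pair of Gromov–Witten series lies in $\mathcal G$. Since $E$ is arbitrary, Theorem A follows. ∎

## 7. Proofs of the corollaries

### Corollary B

Walcher's tadpole cancellation [Wa] predicts that $RGW_{g,d}=0$ on a real quintic when $g\equiv d\pmod2$. Georgieva–Zinger [GZ2, §1.3] proved this in genus zero, and in higher genus under an independence hypothesis. We prove it for the Fermat quintic by a symmetry argument of the kind used for $\mathbb P^3$. This is enough, because all smooth quintics have the same complex invariants.

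Let $X=\{x_0^5+\dots+x_4^5=0\}$, with the standard conjugation. The map $x_j\mapsto x_j^5$ is a homeomorphism from $X^\phi$ to $\mathbb{RP}^3$. So $H^1(X^\phi;\mathbb Z_2)=\mathbb Z_2$. Its generator $w$ is $w_1$ of the real part of $\mathcal O(1)$, since this class is nonzero on the real line
$$\gamma=\{[x:x:-2^{1/5}x:y:-y]\}\subset X^\phi .$$

Let $\mathfrak o$ be a real orientation with $L$ trivial, given by a real holomorphic volume form $\Omega$ and a spin structure. Let $-\mathfrak o$ be its image under the automorphism $-1$ of $TX$. Passing from $\mathfrak o$ to $-\mathfrak o$ multiplies $RGW_{g,d}$ by $(-1)^{g-1}$, because the real Cauchy–Riemann operator on $f^*TX$ has index $3(1-g)$.

Let $\iota$ exchange $x_0$ and $x_1$. It is a symplectomorphism commuting with $\phi$ and preserving degrees, so $\iota^*\mathfrak o$ and $\mathfrak o$ give the same invariants. Since $\iota^*\Omega=-\Omega$, the real orientations $\iota^*\mathfrak o$ and $-\mathfrak o$ differ at most in their spin structures.

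We compare these spin structures on $\gamma$, which $\iota$ fixes pointwise. Along $\gamma$, the map $d\iota$ is a reflection of $TX^\phi$. Its $(-1)$-eigenline is the normal line of the hyperplane $\{x_0=x_1\}$, which is a Möbius bundle over $\gamma$. So $-d\iota$ is a loop of half-turns whose axis reverses direction along the loop.

In a trivialization, this loop lifts to a path of unit imaginary quaternions from some $v$ to $-v$. It is therefore nontrivial in $\pi_1(SO(3))$. Hence the two spin structures differ by $w$.

Changing the spin structure over one real circle of the domain reverses the orientation of the moduli space [GZ1, §5]. The class $w$ evaluates to $d$ modulo 2 on the real locus of a degree $d$ map. So changing the spin structure by $w$ multiplies $RGW_{g,d}$ by $(-1)^d$. Altogether,
$$RGW_{g,d}=(-1)^{g-1+d}\,RGW_{g,d}.$$

Thus $RGW_{g,d}=0$ for $g\equiv d \pmod 2$. The transformation (1.2) preserves the parity of both the genus and the degree, so $n^{\mathbb R}_{h,d}=0$ for $h\equiv d\pmod 2$. By Theorem A(3), $n_{h,d}$ is even. ∎

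### Corollary C

By (C1), only finitely many classes below a given area contain curves. Rationality then follows from (1.1), (1.2) and the finiteness of both families of BPS numbers.

Define integers $r_{j,A}$ and $c_{j,A}$ by the expansions in $\mathbb Z((y))$
$$\sum_hn^{\mathbb R}_{h,A}(y^{-1}-y)^{h-1}=\sum_jr_{j,A}\,y^j,\qquad\sum_hn_{h,A}(2-y-y^{-1})^{h-1}=\sum_jc_{j,A}\,y^j .$$
Conjugation gives $c_{j,A}=c_{j,\bar A}$. Summing over $k$ in (1.1) and (1.2) gives
$$Z=\prod_{A=\bar A}\prod_j\frac{(1+y^jq^A)^{(r_{j,A}-c_{j,A})/2}}{(1-y^jq^A)^{(r_{j,A}+c_{j,A})/2}}\ \cdot\prod_{\{A,\bar A\},\ A\ne\bar A}\ \prod_j(1-y^{2j}q^{A+\bar A})^{-c_{j,A}} .$$
We have $y^{-1}-y\equiv2-y-y^{-1}\pmod 2$. So Theorem A(3) gives $r_{j,A}\equiv c_{j,A}\pmod2$ for $A=\bar A$, and all the exponents are integers. ∎

### Corollary D

We may assume $A=\bar A$. Take $J\in\mathcal J^*$ and $E=a=\omega(A)$. Let $\nu$ be the coefficient of $q^A$ in the real contribution of a cluster. It is a count with values in $\mathbb Q((u))$. It satisfies H($a$) trivially, and it vanishes on elementary clusters of non-real curves.

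By Lemma 4.1(a) and primitivity, every stable map of class $A$ has as its image an embedded nondegenerate curve of class $A$. These curves are isolated in $\mathcal S_E(J)$ by Lemma 5.1(d). They are finite in number: by (C1) and primitivity, any limit of them is a nondegenerate curve of area $E$, and so is itself isolated. They therefore form a cluster.

The coefficient of $q$ in $R_h$ is $(2\sinh\frac u2)^{h-1}$. Lemma 5.1(a) and Propositions 5.2 and 6.2 now give
$$\sum_gRGW_{g,A}\,u^{g-1}=\sum_{C=\bar C,\ [C]=A}\pm\Big(2\sinh\frac u2\Big)^{\operatorname{genus}(C)-1}.$$
Comparing with (1.2) proves the claim. ∎
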